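\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Optimal Inapproximability beyond the Uniqueness Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The partition function of the hardcore model on graphs of maximum degree $d$ has no polynomial time approximation scheme above the tree uniqueness threshold $\lambda_c(d)$, unless NP$=$RP. We determine how large the error of an efficient algorithm has to be. For all $d\ge3$ and all $\lambda>\lambda_c$ the best achievable factor on $n$ vertices is
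\[
(1+\lambda)^{\Theta((1-\lambda_c/\lambda)^2)\,n},
\]
with absolute implied constants. For large degree we find the exact constant, assuming the Unique Games Conjecture. When $d$ and $\lambda d$ tend to infinity it is $1/4$, and a linear program attains it on all graphs. In particular the optimal factor for counting independent sets is $2^{n/4}$. When $\lambda=c/d$ and the graph has no $4$-cycles, it is half the integrality gap of a mean field semidefinite program.

For occupation probabilities we obtain the exact answer at every degree and fugacity, assuming only NP$\ne$RP. The optimal additive error is $(p^+-p^-)/2$, where $p^\pm$ are the densities of the two extremal semi-translation invariant Gibbs measures on the $d$-regular tree.
\end{abstract}

\maketitle

\section{Introduction}

The hardcore model with fugacity $\lambda>0$ on a finite graph $G$ gives each independent set $I$ the probability $\lambda^{|I|}/Z_G(\lambda)$. On graphs of maximum degree $d$, the complexity of approximating the partition function $Z_G$ changes at
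\[
\lambda_c(d)=\frac{(d-1)^{d-1}}{(d-2)^d},
\]
the uniqueness threshold of the $d$-regular tree. Weitz~\cite{Weitz} gave an FPTAS for $\lambda<\lambda_c$. Sly~\cite{Sly} proved that, unless NP$=$RP, there is no FPRAS when $\lambda_c<\lambda<\lambda_c+\eps(d)$, or when $\lambda=1$ and $d\geq6$. Hardness is now known for all $\lambda>\lambda_c$~\cite{GGSVY,GSV16,SS}, even within a factor $e^{an}$ for some unspecified $a=a(d,\lambda)>0$~\cite{SS}.

In this paper we ask for the optimal factor. Let $\gamma(d,\lambda)$ be the infimum of those $\gamma>0$ for which a randomized polynomial time algorithm, given any $n$-vertex graph $G$ of maximum degree at most $d$, returns with probability at least $3/4$ a number $\widehat Z$ with
\[
(1+\lambda)^{-\gamma n}\le \widehat Z/Z_G(\lambda)\le(1+\lambda)^{\gamma n}.
\]
Since $1\le Z_G\le(1+\lambda)^n$ we always have $\gamma(d,\lambda)\le1/2$. The results above say that $\gamma(d,\lambda)>0$ beyond the threshold. Our first result gives its order throughout that region.

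\begin{maintheorem}\label{t:order}
There are absolute constants $C_1,C_2>0$ such that, unless NP$=$RP, for every $d\ge3$ and every $\lambda>\lambda_c(d)$,
\[
C_1\Big(1-\frac{\lambda_c(d)}\lambda\Big)^2\le\gamma(d,\lambda)\le C_2\Big(1-\frac{\lambda_c(d)}\lambda\Big)^2 .
\]
The upper bound is unconditional.
\end{maintheorem}

For large degree we identify the constant. The next two lower bounds use Khot's Unique Games Conjecture (UGC)~\cite{Khot}. A proof of it has been announced in~\cite{OpenAI}, and we keep it as an explicit hypothesis.

\begin{maintheorem}\label{t:quarter}
For every rational $\lambda>0$, a deterministic polynomial time algorithm approximates $Z_G(\lambda)$ within a factor $(1+\lambda)^{n/4}$ on all $n$-vertex graphs. If the UGC holds and NP$\ne$RP, then
\[
\gamma(d,\lambda)\to\tfrac14\qquad\text{as }\min\{d,\lambda d\}\to\infty .
\]
\end{maintheorem}

Thus the number of independent sets can be approximated within $2^{n/4}$, but not within $2^{(1/4-\eps)n}$ once $d\geq d(\eps)$. The remaining large degree regime is $\lambda=c/d$, which contains the threshold $\lambda_c\sim e/d$. Define $\gamma^\circ(d,\lambda)\le\gamma(d,\lambda)$ in the same way for graphs with no $4$-cycle. Let $\Gamma(c)$ be half the additive integrality gap of the semidefinite program in Section~\ref{s:sdp}.

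\begin{maintheorem}\label{t:meanfield}
If the UGC holds and NP$\ne$RP, then for every $c>0$,
\[
\lim_{d\to\infty}\gamma^\circ(d,c/d)=\Gamma(c).
\]
The limit is $0$ for $c\le e$, is of order $(1-e/c)^2$ for $c>e$, and tends to $1/4$ as $c\to\infty$.
\end{maintheorem}

An FPRAS for the partition function would compute the occupation probability $\P_G(\sigma_v=1)=1-Z_{G-v}/Z_G$ to any accuracy. For this quantity we determine the optimal error exactly, with no limit in $d$ and no use of the UGC. Let $p^-<p^+$ be the occupation probabilities of the root of the $d$-regular tree under the two extremal semi-translation invariant Gibbs measures.

\begin{maintheorem}\label{t:marginal}
Let $d\ge3$, let $\lambda>\lambda_c(d)$ be rational and let $\eps>0$ be small. On graphs of maximum degree at most $d$, the probability $\P_G(\sigma_v=1)$ can be computed within additive error $\frac12(p^+-p^-)+\eps$ in deterministic polynomial time. It is NP-hard, under randomized reductions, to distinguish
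\[
\P_G(\sigma_v=1)\ge p^+-\eps\qquad\text{from}\qquad\P_G(\sigma_v=1)\le p^-+\eps .
\]
Hence, unless NP$=$RP, the infimum of the additive errors achievable in polynomial time is $\frac12(p^+-p^-)$.
\end{maintheorem}

So the computational and physical transitions share their order parameter as well as their location.

\subsection{Background and Previous Results}

Dyer, Frieze and Jerrum~\cite{DFJ} introduced random bipartite graphs as gadgets for this problem. Mossel, Weitz and Wormald~\cite{MWW} analysed them by the second moment method and conjectured that $\lambda_c$ is the computational threshold. Sly~\cite{Sly} proved this near $\lambda_c$, using the two phases of a gadget to encode Max-Cut. His technical condition was dealt with in~\cite{GGSVY,GSV16}, and Sly and Sun~\cite{SS} covered the whole non-uniqueness region by local weak convergence. At $\lambda_c$ itself there is an FPRAS~\cite{CCYZ}.

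The closest quantitative work is that of Ju, Liu and Yin~\cite{JLY}. For $\lambda=(1+\delta)\lambda_c$ with $\delta$ small, they approximate $Z_G$ in time $e^{O(n\delta^2/d)}\mathrm{poly}(n)$. For fixed $d$ and $\delta=\Theta(n^{-a})$ with $0<a<1/2$, they prove hardness within a factor $e^{\Omega(n\delta^2/d)}$. The near-critical scale in Theorem~\ref{t:order} therefore appears already in their work, for distances that vanish with $n$. Theorem~\ref{t:order} treats every fixed pair $(d,\lambda)$, uniformly, and matches the lower bound with a polynomial time algorithm. That marginals have no FPRAS follows from self-reducibility (see e.g.~\cite{BGS}), but this argument excludes only inverse polynomial errors.

\subsection{Proof Techniques}

The lower bound in Theorem~\ref{t:order} keeps the Max-Cut encoding of~\cite{Sly,SS}, but we analyse the whole graph at once. A first moment calculation, written in variables related to the matrix norms of~\cite{GSV15}, bounds the partition function from above. For the other direction we switch edges until the graph is bipartite, bound the effect of each switch by the tree recursion, and apply Ruozzi's inequality~\cite{Ruozzi} (which is also used for the bipartite hardcore model in~\cite{GS}). The algorithm splits the fugacity as in the field dynamics of~\cite{CFYZ} and samples the supercritical part from local estimates. The resulting loss is a relative entropy, so it is quadratic in the error of the estimates.

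The linear program of Theorem~\ref{t:quarter} is a counting analogue of the relaxation of Nemhauser and Trotter~\cite{NT}. Its dual gives a weighted form of the Kahn--Zhao bound~\cite{Kahn,Zhao}, which we prove with Finner's inequality, following~\cite{LZ}. The matching hardness is a short deduction from~\cite{KR,AKS}. For Theorem~\ref{t:meanfield} we show that the free energy is given by a mean field functional, using correlation rounding as in~\cite{JKR}, and then apply Raghavendra's theorem~\cite{Rag}. Theorem~\ref{t:marginal} combines Sly's gadget with an additive version of Weitz's comparison between trees.

\subsection{Preliminaries}\label{s:prelim}

We identify an independent set with its indicator $\sigma$, and write $\ind(H)$ for the independence number of $H$. Open and closed neighbourhoods are $N(\cdot)$ and $N[\cdot]$. The entropies of $(x,1-x)$ and $(x,y,1-x-y)$ are $h(x)$ and $h(x,y)$. Throughout,
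\[
k=d-1,\qquad b=\log(1+\lambda),\qquad\delta=\log(\lambda/\lambda_c).
\]
The symbols $\asymp,\lesssim,\gtrsim$ hide absolute positive constants. We allow randomized reductions, since NP$\subseteq$BPP implies NP$=$RP. As $\frac1n\log Z_G$ is $1$-Lipschitz in $\log\lambda$, so is $b\,\gamma(d,\lambda)$. We may therefore take $\lambda$ rational when bounding $\gamma$.

Let $f(r)=\lambda(1+r)^{-k}$ be the tree recursion for the odds of occupation. For $\lambda>\lambda_c$ there is a unique pair $r^-<r^+$ with $f(r^\pm)=r^\mp$, and the intervals $f^{\circ\ell}([0,\infty])$ decrease to $[r^-,r^+]$ (see~\cite{Kelly,MWW}). We have
\[
p^\pm=\frac{r^\pm}{1+r^++r^-},\qquad
\frac{p^\pm}{1-p^\pm}=\frac{\lambda}{(1+r^\mp)^{d}} .
\]
Put $q^\pm=r^\pm/(1+r^\pm)$, $t^\pm=\log r^\pm$ and $s=t^+-t^-$. Define
\begin{equation}\label{e:Q}
Q(r_1,r_2,r_3,r_4)=\frac{(1+r_1+r_2)(1+r_3+r_4)}{(1+r_1+r_3)(1+r_2+r_4)}
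=1+\frac{(r_1-r_4)(r_3-r_2)}{(1+r_1+r_3)(1+r_2+r_4)}
\end{equation}
and
\[
J=\log Q(r^+,r^-,r^+,r^-)=\log\frac{(1-q^+q^-)^2}{(1-(q^+)^2)(1-(q^-)^2)}>0 .
\]
Lemma~\ref{l:scale} below shows that
\begin{equation}\label{e:scale}
s\le2,\qquad s^2\asymp\delta,\qquad r^\pm\asymp\lambda\asymp b\asymp\frac1d,\qquad J\asymp \frac{s^2}{d^2}
\qquad\text{when }0<\delta\le\tfrac18 .
\end{equation}

\subsubsection{The mean field program}\label{s:sdp}
A \emph{weighted graph} $W$ is a probability vector $(m_u)$ on a finite set, together with a symmetric nonnegative matrix $(w_{uv})$ such that $\sum_vw_{uv}\le m_u$. It is loopless if all $w_{uu}=0$. With $\varphi(x)=x-x\log x$, set
\[
\opt(W)=\max_{0\le x_u\le1}\Big\{\sum_um_u\varphi(x_u)-\frac c2\sum_{u,v}w_{uv}x_ux_v\Big\}.
\]
Let $\opt_q(W)$ be the maximum with all $x_u$ in $A_q=\{0,1/q,\dots,1\}$. Its basic semidefinite relaxation is
\[
\sdp_q(W)=\max\Big\{\sum_um_u\sum_{a\in A_q}\varphi(a)\|\xi_{u,a}\|^2-\frac c2\sum_{u,v}w_{uv}\sum_{a,a'\in A_q}aa'\langle\xi_{u,a},\xi_{v,a'}\rangle\Big\}.
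\]
Here, for each $u$, the vectors $(\xi_{u,a})_a$ are orthogonal and sum to a unit vector not depending on $u$, and $\langle\xi_{u,a},\xi_{v,a'}\rangle\ge0$ whenever $w_{uv}>0$. We define
\[
\Gamma_q(c)=\frac12\sup_{W\text{ loopless}}\big(\sdp_q(W)-\opt_q(W)\big),\qquad
\Gamma(c)=\limsup_{q\to\infty}\Gamma_q(c).
\]

\subsection{Comments and Open Problems}

We do not determine $\gamma(d,\lambda)$ exactly at fixed $d$. Letting $\lambda\to\infty$ shows that this would include finding the optimal additive approximation to the independence number at each fixed degree. We also do not know whether Theorem~\ref{t:meanfield} remains true when $4$-cycles are allowed, and we have no closed form for $\Gamma$. In our hardness results $d$ and $\lambda$ do not depend on $n$.

In Section~\ref{s:main} we deduce the four theorems from estimates which are proved afterwards. Section~\ref{s:partition} analyses the random graph of the reduction, Section~\ref{s:tree} contains the calculations on the tree, and Section~\ref{s:variational} proves the two variational bounds.

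\section{Proof of Theorems \ref{t:order}--\ref{t:marginal}}\label{s:main}

\subsection{Construction of $G_H$}
Let $H$ be a cubic graph on $N$ vertices, and let $\beta(H)$ be the least fraction of its edges left uncut by a bipartition. Fix a rational $\eta\in(0,\frac12]$, and let $m\ge N$ be the least integer for which $\eta m/3$ is an integer.
\begin{itemize}
\item There are $2N$ classes $i=(x,\pm)$, with $x\in V(H)$. Let $P$ be the symmetric stochastic matrix with $P_{(x,\pm),(x,\mp)}=1-\eta$, with $P_{(x,\pm),(y,\pm)}=\eta/3$ for $xy\in E(H)$, and with all other entries zero.
\item Each class has $dm$ slots. Fix a perfect matching of all the slots with $dmP_{ij}$ pairs between classes $i$ and $j$.
\item Independently in each class, distribute the slots uniformly at random among $m$ vertices, $d$ to each. Every matched pair of slots becomes an edge.
\end{itemize}
This gives a $d$-regular loopless multigraph $G_H$ on $n=2Nm$ vertices. Merging parallel edges does not change its partition function. Let
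\[
\Phi=\frac12\sum_\pm\big(p^\pm\log\lambda-kh(p^\pm)\big)+\frac d2h(p^+,p^-)
\]
be the Bethe free energy of the bipartite phases.

\begin{theorem}\label{t:GH}
For each $\eps\in(0,1)$ there is $a(\eps)>0$ with the following property. Whenever $d\ge3$ and $0<\delta\le\frac18$, one can choose $\eta$ so that $\Delta:=d\eta J/4\ge a(\eps)\delta^2/d$ and, with high probability as $N\to\infty$,
\[
\Phi-\beta(H)\Delta-o(1)\le\frac1n\log Z_{G_H}\le\Phi-(1-\eps)\beta(H)\Delta+o(1).
\]
Moreover, with high probability only $o(n)$ edges of $G_H$ lie on $4$-cycles.
\end{theorem}

This is proved in Section~\ref{s:partition}.

\subsection{Reduction from Max-Cut}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:order}]
There are absolute constants $\beta_0<\beta_1$ such that distinguishing $\beta(H)\le\beta_0$ from $\beta(H)\ge\beta_1$ is NP-hard for cubic graphs~\cite{BK}. Fix $\eps$ with $(1-\eps)\beta_1>\beta_0$.

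Suppose first that $\delta\le\frac18$. By Theorem~\ref{t:GH} and~\eqref{e:scale}, the values of $\log Z_{G_H}$ in the two cases are separated by a gap $\gtrsim\delta^2bn$. Deleting an edge changes $\log Z$ by at most $b$, so the gap survives when we delete all edges on $4$-cycles. Hence
\begin{equation}\label{e:near}
\gamma(d,\lambda)\ge\gamma^\circ(d,\lambda)\gtrsim\delta^2\geq(1-\lambda_c/\lambda)^2 .
\end{equation}

For $\delta>\frac18$ we must show that $\gamma(d,\lambda)\gtrsim1$. Fix $d_1$ such that $\lambda_c(j)\le e^{1/16}\lambda_c(j+1)$ for all $j\ge d_1$. Let $d'\in[3,d]$ be the least degree with $\lambda\ge e^{1/16}\lambda_c(d')$. Both $\gamma$ and $\gamma^\circ$ are nondecreasing in the degree, so it suffices to treat $d'$. If $d'>d_1$, then $\lambda\le e^{1/8}\lambda_c(d')$ and~\eqref{e:near} applies to $d'$.

This leaves the finitely many degrees $d'\le d_1$. For each of them, $\gamma(d',\cdot)$ is continuous on $[e^{1/16}\lambda_c(d'),\infty)$, and it is positive there by the exponential inapproximability theorem of~\cite{SS}. For $\lambda\geq1$ we have
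\[
\ind(G)\log\lambda\le\log Z_G\le\ind(G)\log\lambda+n\log2 .
\]
It is NP-hard to approximate $\ind(G)$ within a small constant times $n$ at maximum degree $3$~\cite{BF}. So $\gamma(d',\lambda)$ stays away from $0$ as $\lambda\to\infty$, and its infimum is positive.
\end{proof}

When $\lambda<\lambda_c(d_1)$ the last case does not occur. In that range the lower bound therefore holds for $\gamma^\circ$ as well.

\subsection{Local estimates and the matching algorithm}
The following is proved in Section~\ref{s:tree}.

\begin{theorem}\label{t:local}
Let $\lambda>\lambda_c(d)$ and $\eps>0$. There is an $\ell$ with the following property. Let $G$ have maximum degree at most $d$ and vertex fugacities in $[0,\lambda]$, and let $v$ have fugacity $\lambda$. From the ball of radius $\ell$ about $v$ one can compute numbers $0<\underline p\le\P_G(\sigma_v=1)\le\overline p<1$ such that
\[
\overline p-\underline p\le p^+-p^-+\eps,\qquad\overline p\le e^{2s}\underline p .
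\]
\end{theorem}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:order}]
Since $\gamma\le\frac12$ we may assume $\delta\le\frac18$. Put $\lambda_0=\lambda_c^2/\lambda<\lambda_c$ and $\tau=1-\lambda_0/\lambda\le2\delta\le\frac14$. Sample $\sigma$ from the hardcore model and mark each occupied vertex independently with probability $\tau$. The marked set $S$ is independent and has law
\[
\mu(S)=\omega(S)/Z_G(\lambda),\qquad \omega(S)=(\lambda-\lambda_0)^{|S|}Z_{G-N[S]}(\lambda_0).
\]
Order the vertices $v_1,\dots,v_n$ and condition on $S'=S\cap\{v_1,\dots,v_{i-1}\}$. If $v_i\in N(S')$ then $v_i\notin S$. Otherwise $v_i\in S$ with probability $\tau p$, where $p$ is its occupation probability in $G-N[S']$ with fugacity $\lambda_0$ at $v_1,\dots,v_{i-1}$ and $\lambda$ elsewhere.

Let $\nu$ be the law obtained by replacing $p$ at every step with the number $\overline p$ of Theorem~\ref{t:local}. The relative entropy of one step is at most its $\chi^2$-divergence, which by~\eqref{e:scale} is
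\[
\frac{\tau^2(\overline p-p)^2}{\tau p(1-\tau p)}\le\frac43\tau\lambda(e^{2s}-1)^2\lesssim b\delta^2 .
\]
The chain rule gives
\[
0\le\log Z_G(\lambda)-\E_\nu\log\frac{\omega(S)}{\nu(S)}=\E_\nu\log\frac{\nu(S)}{\mu(S)}\lesssim\delta^2bn .
\]
We can sample from $\nu$ and evaluate $\nu(S)$, and Weitz's FPTAS approximates $\omega(S)$. Since $|\log(\omega(S)/\nu(S))|=O_{d,\lambda}(n)$, polynomially many samples estimate the expectation to any fixed additive accuracy. Thus $\gamma(d,\lambda)\lesssim\delta^2\asymp(1-\lambda_c/\lambda)^2$.
\end{proof}

\subsection{Large degree}
Let $M(G)$ be the value of the program
\begin{equation}\label{e:LP}
\max\sum_u(z_u-y_u)\quad\text{subject to}\quad0\le z_u\le b,\quad y_u\ge0,\quad\sum_{v\in N(u)}(z_v-y_u)_+\le\log2
\end{equation}
for all vertices $u$. With one extra variable for each directed edge this is a linear program of polynomial size. The next two theorems are proved in Section~\ref{s:variational}.

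\begin{theorem}\label{t:LP}
For every $n$-vertex graph $G$ and every $\lambda>0$,
\[
0.54\,M(G)\le\log Z_G(\lambda)\le\tfrac12\big(bn+M(G)\big).
\]
\end{theorem}

\begin{theorem}\label{t:MF}
Let $\lambda=c/d\le\frac12$. If $G$ has $n$ vertices, maximum degree at most $d$ and no $4$-cycle, then $\log Z_G=B(G)+O_c(\lambda^{6/5}n)$, where
\[
B(G)=\lambda\max_{0\le x_v\le1}\Big\{\sum_v\varphi(x_v)-\lambda\sum_{uv\in E(G)}x_ux_v\Big\}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:quarter}]
The interval in Theorem~\ref{t:LP} has length $bn/2-0.04M(G)$, and the algorithm returns its midpoint as an estimate of $\log Z_G$. Since $M(G)\ge\min\{b,\log2\}$, there is room for rounding errors.

For the lower bound we use the bounded degree form, due to Austrin, Khot and Safra~\cite{AKS}, of the theorem of Khot and Regev~\cite{KR}. Under the UGC, for each $\eps>0$ there is a $D$ such that it is NP-hard, under randomized reductions, to distinguish
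\begin{equation}\label{e:AKS}
\ind(H)\ge(\tfrac12-\eps)N\qquad\text{from}\qquad\ind(H)\le\eps N
\end{equation}
for $N$-vertex graphs $H$ of maximum degree $D$. Replace each vertex of $H$ by $j=\lfloor d/D\rfloor$ nonadjacent copies, and each edge by a complete bipartite graph. The resulting graph $G$ has $n=jN$ vertices, maximum degree at most $d$, and $Z_G(\lambda)=Z_H(e^{jb}-1)$. Hence
\[
jb\,\ind(H)\le\log Z_G(\lambda)\le jb\,\ind(H)+N\log2 .
\]
It follows that $\gamma(d,\lambda)\ge\frac14-\eps-\frac{\log2}{2jb}$. Finally, $jb\to\infty$ when $\min\{d,\lambda d\}\to\infty$.
\end{proof}

For Theorem~\ref{t:meanfield} we need to realize a weighted graph by a hardcore model.

\begin{lemma}\label{l:realize}
Fix $c,\eps>0$, let $d\geq d(c,\eps)$ and let $\lambda=c/d$. Given a weighted graph $W$, possibly with loops, one can construct in randomized polynomial time a graph $G$ of maximum degree at most $d$ with no $4$-cycle such that, with probability at least $1-\eps$,
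\[
\Big|\frac{\log Z_G(\lambda)}{b\,|V(G)|}-\opt(W)\Big|\le\eps .
\]
\end{lemma}

\begin{proof}
Let $W$ have $N$ points, all with $m_u>0$, and put $n=2d^5N$. Take a class of $n_u=\lceil m_un\rceil$ vertices for each $u$. Perform $dn/2$ independent trials. Each trial selects the ordered pair $(u,v)$ with probability $w_{uv}$ and joins independent uniform vertices of the two classes. With the remaining probability it does nothing.

For $x\in[0,1]^{V(G)}$ let $\bar x_u$ be the average of $x$ over class $u$. Hoeffding's inequality and a union bound over the grid of mesh $1/d$ show that, with probability tending to $1$ as $d\to\infty$, simultaneously for all $x$,
\begin{equation}\label{e:sample}
\sum_{ij\in E(G)}x_ix_j=\frac{dn}2\sum_{u,v}w_{uv}\bar x_u\bar x_v+O(d^{2/3}n).
\end{equation}

Each degree has mean at most $d$ and variance at most $2d$, so $\E\sum_i(\deg i-d)_+=O(\sqrt d\,n)$. The expected size of a ball of radius $3$ is at most $2d^3$. Exposing one endpoint last, we see that a given trial produces a loop, a repeated edge or an edge on a $4$-cycle with probability at most $2d^3\sum_um_u/n_u\le2d^3N/n$. By Markov's inequality, with probability tending to $1$ we can remove all these edges and all excess degree with $O(d^{2/3}n)$ deletions. This preserves~\eqref{e:sample}.

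Since $\varphi$ is concave, $\sum_i\varphi(x_i)$ is largest, for given class averages, when $x$ is constant on classes. Therefore $B(G)=\lambda n(\opt(W)+O_c(d^{-1/3}))$. Now apply Theorem~\ref{t:MF}, noting that $b/\lambda\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:meanfield}]
By uniform continuity, $0\le\opt(W)-\opt_q(W)\le\eps_q$ for all $W$, where $\eps_q\to0$. Given $G$, let $W$ have $m_u=1/n$, and $w_{uv}=1/(dn)$ on the edges of $G$. Then $B(G)=\lambda n\opt(W)$. The number $\sdp_q(W)-\Gamma_q(c)$ is within $\Gamma_q(c)$ of $\opt_q(W)$, and can be computed to any fixed accuracy in polynomial time. Theorem~\ref{t:MF} gives
\[
\limsup_{d\to\infty}\gamma^\circ(d,c/d)\le\Gamma_q(c)+\eps_q .
\]

Conversely, consider the constraint satisfaction problem on the alphabet $A_q$ with the two payoff functions
\[
\varphi(x)\qquad\text{and}\qquad\tfrac12\big(\varphi(x)+\varphi(y)-cxy\big).
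\]
Its instances of total weight one are exactly the weighted graphs: the ordered pair $(u,v)$ has weight $w_{uv}$ after symmetrizing, and the unary constraint at $u$ has weight $m_u-\sum_vw_{uv}$. Raghavendra's theorem~\cite{Rag} applies to any finite family of bounded real payoffs over a finite alphabet. It states that if some instance has basic semidefinite value $v_1$ and optimum $v_0$, then under the UGC, for every $\eps>0$, it is NP-hard to distinguish instances of optimum at least $v_1-\eps$ from instances of optimum at most $v_0+\eps$. Together with Lemma~\ref{l:realize} this gives
\[
\liminf_{d\to\infty}\gamma^\circ(d,c/d)\ge\Gamma_q(c)-\eps_q .
\]
Letting $q\to\infty$ proves convergence to $\Gamma(c)$.

For $c\le e$ we have $c/d<\lambda_c(d)$, so the limit is $0$ by~\cite{Weitz}. For $c>e$ its order follows from Theorem~\ref{t:order}, whose lower bound holds for $\gamma^\circ$ at small $\lambda$. Finally take $H$ as in~\eqref{e:AKS}, with $m_u=1/N$ and with $w_{uv}=1/(DN)$ on its edges. If $c\ge D^2$, each edge inside $\{u:x_u>c^{-1/4}\}$ costs at least $1/N$, and so
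\[
\ind(H)/N\le\opt(W)\le\ind(H)/N+\varphi(c^{-1/4}).
\]
Lemma~\ref{l:realize} now gives $\liminf_{c\to\infty}\Gamma(c)\ge\frac14$, while $\Gamma\le\frac14$ by Theorem~\ref{t:quarter}.
\end{proof}

\subsection{Occupation probabilities}
We use the gadget of~\cite[Theorem 2.1]{Sly}, which was extended to all $\lambda>\lambda_c$ in~\cite{GGSVY,GSV16}. See~\cite{CGG} for the following formulation. Given $t$ and $\eps'$, one can construct in randomized time $\mathrm{poly}(t,1/\eps')$ a graph of maximum degree $d$, two disjoint sets $T^\pm$ of $t$ terminals of degree at most $d-1$, and a phase $Y(\sigma)\in\{\pm1\}$, such that with probability at least $3/4$:
\begin{itemize}
\item each phase has probability at least $1/\mathrm{poly}(t,1/\eps')$;
\item given $Y=\pm$, the law of the terminals is pointwise within a factor $1\pm\eps'$ of the product measure with density $q^\pm$ on $T^+$ and $q^\mp$ on $T^-$.
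\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t:marginal}]
The algorithm returns $(\underline p+\overline p)/2$ from Theorem~\ref{t:local}.

For hardness, suppose we must decide whether $\ind(H)\ge K$, where $H$ has vertices $1,\dots,N$ and $K\le N$. For $y\in\{\pm1\}^{\{0,\dots,N\}}$ put $z_i=(1+y_i)/2$ and
\[
\mathcal E(y)=z_0\sum_{i=1}^Nz_i-2\sum_{ij\in E(H)}z_iz_j+(1-z_0)(K-\tfrac12).
\]
The maximum of $\mathcal E$ is $\ind(H)$ on $\{y_0=1\}$, and $K-\frac12$ on $\{y_0=-1\}$.

Take copies $0,\dots,N$ of one gadget with $t=N^5$ and $\eps'=N^{-2}$, and let $y$ be their vector of phases. We attach edges and vertices to the terminals, using each terminal at most once. Up to an overall factor $1+o(1)$, their effect on the weight of $y$ can be computed from the product measures, as follows.
\begin{itemize}
\item An edge from $T_i^+$ to $T_j^+$ together with an edge from $T_i^-$ to $T_j^-$ contributes a constant times $e^{-Jy_iy_j/2}$. Exchanging $T_j^+$ and $T_j^-$ reverses the sign.
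\item A pendant vertex at $T_i^-$ contributes $1+\lambda(1-q^{-y_i})$, which is a constant times $e^{J'y_i}$ with $J'>0$. Using $T_i^+$ reverses the sign.
\end{itemize}
With $O_{d,\lambda}(N^4)$ terminals per copy we can therefore match each nonconstant coefficient of the quadratic polynomial $N^3\mathcal E(y)$ to within $O_{d,\lambda}(1)$. Finally add a vertex $v$ adjacent to $d$ unused terminals of $T_0^-$.

In the resulting graph, $y$ has probability proportional to $\exp(N^3\mathcal E(y)+O_{d,\lambda}(N^2))$. So with probability $1-o(1)$ we have $y_0=1$ if $\ind(H)\ge K$, and $y_0=-1$ otherwise. Given $y$ with $y_0=\pm1$, the odds that $v$ is occupied are
\[
(1+o(1))\lambda(1-q^\mp)^d=(1+o(1))\frac{p^\pm}{1-p^\pm}.
\]
Thus $\P(\sigma_v=1)$ is $p^++o(1)$ in the first case and $p^-+o(1)$ in the second.
\end{proof}

\section{The partition function of $G_H$}\label{s:partition}

In this section we prove Theorem~\ref{t:GH}. Let $\rho(t)=(dt-\log\lambda)/k$ and
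\[
\psi(t,t')=\log(1+e^t+e^{t'})-\frac kd\log(1+e^{\rho(t)})-\frac kd\log(1+e^{\rho(t')}).
\]
Put $D(t,t')=\psi(t^+,t^-)-\psi(t,t')$. The terms in one variable cancel in the identity
\begin{equation}\label{e:rect}
D(t_1,t_3)+D(t_2,t_4)=D(t_1,t_2)+D(t_3,t_4)+\log Q(e^{t_1},e^{t_2},e^{t_3},e^{t_4}).
\end{equation}
We need the following estimate, proved in Section~\ref{s:tree}.

\begin{lemma}\label{l:stable}
For each $\eps\in(0,1)$ there is $a_0(\eps)>0$ such that, whenever $d\ge3$ and $0<\delta\le\frac18$, we have $D\ge0$, and there are disjoint intervals $I^\pm\ni t^\pm$ with the following properties.
\begin{enumerate}
\item $D(t,t')\ge a_0s^4/d^2$, unless one of $t,t'$ lies in $I^+$ and the other in $I^-$.
\item If $t_1,t_3\in I^\pm$ and $t_2,t_4\in I^\mp$, then $\log Q(e^{t_1},e^{t_2},e^{t_3},e^{t_4})\ge(1-\eps)J$.
\end{enumerate}
\end{lemma}

Choose a rational $\eta\in[\eta_0/2,\eta_0]$, where $\eta_0=\min\{\frac12,\,a_0s^4/(2d^2J)\}$. By~\eqref{e:scale} we have $\Delta=d\eta J/4\ge a(\eps)\delta^2/d$, as required.

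\subsection{First Moment Analysis}
Consider a set with $\alpha_im$ vertices in class $i$. Its slots form a uniformly random subset of size $d\alpha_im$ of the slots of that class. Let $\alpha_{ij}$ be the occupied fraction of the slots of class $i$ that are matched to class $j$, so that $\sum_jP_{ij}\alpha_{ij}=\alpha_i$. The set is independent when no matched pair is doubly occupied. For given $(\alpha_{ij})$, the number of such patterns between $i$ and $j$ is a multinomial coefficient, which is at most $\exp(dmP_{ij}h(\alpha_{ij},\alpha_{ji}))$.

There are at most $(dm+1)^{8N}$ choices of $(\alpha_{ij})$, and $\binom m{\alpha m}/\binom{dm}{d\alpha m}\le(dm+1)e^{-kmh(\alpha)}$. Hence
\begin{equation}\label{e:first}
\log\E Z_{G_H}\le o(n)+m\max\Big\{\sum_i\big(\alpha_i\log\lambda-kh(\alpha_i)\big)+\frac d2\sum_{i,j}P_{ij}h(\alpha_{ij},\alpha_{ji})\Big\}.
\end{equation}
By continuity it is enough to bound the expression in braces when all $\alpha_i\in(0,1)$. Define $t_i$ by $e^{\rho(t_i)}=\alpha_i/(1-\alpha_i)$. Then
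\begin{align*}
h(\alpha_{ij},\alpha_{ji})&\le\log(1+e^{t_i}+e^{t_j})-\alpha_{ij}t_i-\alpha_{ji}t_j,\\
\alpha_i\log\lambda-kh(\alpha_i)-d\alpha_it_i&=-k\log(1+e^{\rho(t_i)}),
\end{align*}
where the first line is the Gibbs variational inequality. So the expression in braces is at most $\frac d2\sum_{i,j}P_{ij}\psi(t_i,t_j)$. The densities $p^\pm$ correspond to $t^\pm$, and the pair $(p^+,p^-)$ gives equality in the first line. Therefore $\Phi=\frac d2\psi(t^+,t^-)$, and~\eqref{e:first} gives
\[
\log\E Z_{G_H}\le n\Phi-dm\inf_t\mathcal D(t)+o(n),
\]
where
\[
\mathcal D(t)=(1-\eta)\sum_{x}D(t_{x+},t_{x-})+\frac\eta3\sum_{xy\in E(H)}\big(D(t_{x+},t_{y+})+D(t_{x-},t_{y-})\big).
\]

Call $x$ good, with sign $\pm$, if $(t_{x+},t_{x-})\in I^\pm\times I^\mp$. Give arbitrary signs to the other vertices, which we call bad. At least $\frac32N\beta(H)$ edges of $H$ join equal signs. If such an edge has two good ends, it contributes at least $\frac\eta3(1-\eps)J$ to $\mathcal D$, by~\eqref{e:rect} and Lemma~\ref{l:stable}. A bad vertex contributes at least $a_0s^4/(2d^2)\ge\eta J$, which pays $\frac\eta3J$ for each of its three edges. All terms are nonnegative, so
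\[
dm\,\mathcal D(t)\ge dm\cdot\frac\eta3(1-\eps)J\cdot\frac32N\beta(H)=(1-\eps)\beta(H)\Delta n .
\]
Markov's inequality gives the upper bound in Theorem~\ref{t:GH}.

\subsection{Switching to a Bipartite Graph}
Fix an optimal cut of $H$. For each uncut edge $xy$, pair the $dm\eta/3$ matched pairs of slots between $(x,+)$ and $(y,+)$ with those between $(x,-)$ and $(y,-)$. This gives quadruples of slots $1,2,3,4$ in the classes $(x,+),(x,-),(y,+),(y,-)$, matched as $13$ and $24$. In a fixed order, switch each quadruple to $12$ and $34$.

There are $\beta(H)d\eta n/4$ switches. The final multigraph $G'$ is $d$-regular and bipartite: colour the class $(x,\pm)$ by $\pm$ times the side of $x$ in the cut. After complementing the spins on one side, its edge constraints are log-supermodular. Ruozzi~\cite{Ruozzi} proved that the partition function of a binary model with log-supermodular factors is at least its Bethe approximation. Evaluating the Bethe functional at the edge marginal $(p^+,p^-,1-p^+-p^-)$ gives
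\begin{equation}\label{e:ruozzi}
\log Z_{G'}\ge n\Phi .
\end{equation}

Fix $\ell$. Call a switch regular if, once its two edges are removed, the vertices within distance $\ell$ of its four ends induce four disjoint complete $k$-ary trees of depth $\ell$. Every intermediate graph comes from a fixed matching of slots and the random grouping of slots into vertices. When a bounded neighbourhood is explored, each new slot of a vertex is uniform among $dm-O_{d,\ell}(1)$ possibilities. So a given switch is regular with probability $1-O_{d,\ell}(1/m)$, and with high probability only $o(n)$ switches are not. Each of those changes $\log Z$ by at most $2b$. The same exploration shows that only $o(n)$ edges of $G_H$ lie on $4$-cycles.

For a regular switch, remove the two edges and condition on all spins at distance at least $\ell$ from the four ends. The ends are then independent, with odds $r_1,\dots,r_4\in f^{\circ\ell}([0,\infty])$. The switch multiplies the conditional partition function by $Q(r_1,r_2,r_3,r_4)$. Since $Q$ is monotone in each variable when the others are fixed, its maximum on $[r^-,r^+]^4$ is attained at a corner, and by~\eqref{e:Q} it equals $e^J$. So a regular switch increases $\log Z$ by at most $J+\eps_\ell$, where $\eps_\ell\to0$. With~\eqref{e:ruozzi} we obtain
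\[
\log Z_{G_H}\ge n\Phi-\tfrac14\beta(H)d\eta n(J+\eps_\ell)-o(n).
\]
Letting $\ell\to\infty$ slowly completes the proof of Theorem~\ref{t:GH}.\qed

\section{Recursions on the tree}\label{s:tree}

Let $\lambda>\lambda_c$. Write $\pi(t)=e^t/(1+e^t)$, $F(t)=\log f(e^t)$ and $g=F\circ F$. Then $F'=-k\pi$ and $g'=k^2\pi\tilde\pi$, where $\tilde\pi=\pi\circ F$. Differentiating twice,
\begin{equation}\label{e:logconcave}
(\log g')''=-\pi(1-\pi)-k^2\pi^2\tilde\pi(1-\tilde\pi)-k\pi(1-\pi)(1-\tilde\pi)<0 .
\end{equation}
We have $g'(t^+)=g'(t^-)=\kappa:=k^2q^+q^-$. So $g'>\kappa$ between $t^-$ and $t^+$, and $g'<\kappa$ outside. The mean of $g'$ on $[t^-,t^+]$ is $1$, whence $\kappa<1$. The integral of $g'-\kappa$ over any interval is at most its integral over $[t^-,t^+]$, so
\begin{equation}\label{e:contract}
g(t+u)-g(t)\le\kappa u+(1-\kappa)s\qquad\text{for all }t\in\mathbb R,\ u\ge0 .
\end{equation}
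Also $g'-1$ has at most two zeros. Thus $g(t)-t$ vanishes only at $t^-$, at the fixed point of $F$ and at $t^+$, and its signs on the four complementary intervals are $+,-,+,-$.

\subsection{Estimates near the threshold}

\begin{lemma}\label{l:scale}
The estimates~\eqref{e:scale} hold.
\end{lemma}

\begin{proof}
For $0<w\le1/k$ put
\[
r_w^\pm=\frac{e^{\pm kw}\sinh w}{\sinh((k-1)w)},\qquad
\lambda_w=\frac{\sinh w\,\sinh^k(kw)}{\sinh^{k+1}((k-1)w)} .
\]
Since $1+r_w^\pm=e^{\pm w}\sinh(kw)/\sinh((k-1)w)$, we have $r_w^\pm(1+r_w^\mp)^k=\lambda_w$. So $r^\pm=r_w^\pm$ and $s=2kw\le2$ at fugacity $\lambda_w$. Moreover $\log(\lambda_w/\lambda_c)=\Lambda(L)$, where $L(x)=\log(\sinh x/x)$ and
\[
\Lambda(\phi)=\phi(w)+k\phi(kw)-(k+1)\phi((k-1)w).
\]
As $(1+k^2)/(k+1)\ge k-1$, Jensen's inequality shows that $\Lambda(\phi)\geq0$ for convex nondecreasing $\phi$. On $[0,1]$ we have $L'(0)=0$ and $\frac14\le L''\le\frac13$, so this applies to $L-x^2/8$ and to $x^2/6-L$. Since $\Lambda(x^2)=k(k+1)w^2$, we get
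\[
s^2/32\le\log(\lambda_w/\lambda_c)\le s^2/16 .
\]
By continuity, every $\lambda$ with $0<\delta\le\frac18$ equals some $\lambda_w$. The formulas give $r^\pm\asymp1/d$ and $r^+-r^-\asymp s/d$, and then $J\asymp s^2/d^2$ by~\eqref{e:Q}. Finally $\lambda\asymp\lambda_c\asymp1/d$, so $b\asymp1/d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:stable}]
We have
\[
\partial_{t'}\psi(t,t')=\pi\big(t'-\log(1+e^t)\big)-\pi(\rho(t')),
\]
and the two arguments differ by $(F(t)-t')/k$. So $\partial_{t'}\psi$ has the sign of $F(t)-t'$, and
\begin{equation}\label{e:deriv}
\partial_{t'}\psi(t,t')\asymp\frac{F(t)-t'}{d^2}\qquad\text{when }e^t,e^{t'}\asymp\frac1d .
\end{equation}
Let $\chi(t)=\max_{t'}\psi(t,t')=\psi(t,F(t))$. By the symmetry of $\psi$, the derivative $\chi'(t)$ has the sign of $g(t)-t$, and $\chi'(t)\asymp(g(t)-t)/d^2$ when $e^t\asymp1/d$. Hence the only local maxima of $\chi$ are $t^\pm$, and they are global maxima with the common value $\psi(t^+,t^-)$. This proves $D\ge0$.

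Take $I^\pm=[t^\pm-\theta s,t^\pm+\theta s]$, where $\theta>0$ is small and depends only on $\eps$. When $e^t\asymp1/d$, equation~\eqref{e:logconcave} gives $(\log g')''\asymp-1$. Therefore
\[
\log(g'(t)/\kappa)\asymp(t-t^-)(t^+-t)\qquad\text{on }[t^--1,t^++1].
\]
As $g'$ has mean $1$ on $[t^-,t^+]$, this implies $\log(1/\kappa)\gtrsim s^2$. On $I^\pm$ it gives $|\log(g'/\kappa)|\lesssim\theta s^2$. So for small $\theta$ we have $1-g'\gtrsim s^2$ on $I^\pm$. Integrating twice, we find that
\[
\chi(t^\pm)-\chi(t)\gtrsim\theta^2s^4/d^2
\]
at the endpoints of $I^\pm$. By the sign pattern of $\chi'$, the same bound holds for all $t\notin I^+\cup I^-$. Since $\psi(t,t')\le\min\{\chi(t),\chi(t')\}$, this proves (1) unless $t$ and $t'$ lie in the same interval $I^\pm$. In that case $|F(t)-t^\mp|\lesssim\theta s$, so $|F(t)-t'|\ge s/2$, and~\eqref{e:deriv} gives $D(t,t')\gtrsim s^2/d^2\gtrsim s^4/d^2$.

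For (2), each $e^{t_i}$ is within $O(\theta s/d)$ of $r^+$ or $r^-$, while $r^+-r^-\asymp s/d$. By~\eqref{e:Q}, $Q-1\ge(1-\eps)(e^J-1)$ when $\theta$ is small. Concavity of the logarithm gives $\log Q\ge(1-\eps)J$.
\end{proof}

\subsection{The occupation probability of the root}
The bound on ratios in the next proof is a limiting form of the comparison in~\cite[Section 4]{Weitz}, which we recover from~\eqref{e:contract}. The additive bound requires a further optimization at the root.

\begin{proof}[Proof of Theorem~\ref{t:local}]
By Weitz's theorem~\cite{Weitz}, $\P_G(\sigma_v=1)$ is the occupation probability of the root in the tree of self-avoiding walks from $v$, with certain leaves pinned. Pinnings and missing children can be represented by zero fugacities. We thus have a tree in which the root has $d$ children and fugacity $\lambda$, and every other vertex $u$ has $k$ children and fugacity $\lambda_u\in[0,\lambda]$.

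Cut the tree at depth $\ell-1$ and give the vertices there the interval $[0,\lambda]$. If the children of $u$ have intervals $[x_i,y_i]$, give $u$ the interval
\[
[x,y]=\Big[\lambda_u\prod_i(1+y_i)^{-1},\ \lambda_u\prod_i(1+x_i)^{-1}\Big].
\]
It contains the true odds of $u$ in its subtree. Let $\underline p=x/(1+x)$ and $\overline p=y/(1+y)$ at the root.

For $a\ge1$ the function $z\mapsto\log(1+a(e^z-1))$ is concave on $[0,\infty)$. Consequently, if $j$ intervals satisfy $y_i\le ax_i$, then
\begin{equation}\label{e:equalize}
\prod_i(1+y_i)\le(1+ar)^j,\qquad\text{where }(1+r)^j=\prod_i(1+x_i).
\end{equation}
Let $s_j$ be the supremum of $\log(y/x)$ over all such trees and all non-root vertices $j$ levels above the cut, with $0/0=1$. Then $s_j\le kb$ for $j\ge1$. Apply~\eqref{e:equalize} with $a=e^{s_j}$ at a non-root vertex $j+1$ levels above the cut. Using $\lambda_u\le\lambda$ and then~\eqref{e:contract},
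\[
\frac{1+y}{1+x}\le\frac{1+f(r)}{1+f(ar)}=\Big(\frac{f(f(ar))}{f(f(r))}\Big)^{1/k}\le\exp\frac{\kappa s_j+(1-\kappa)s}k .
\]
Multiplying over $k$ siblings gives $s_{j+2}\le\kappa s_j+(1-\kappa)s$, so $\limsup_js_j\le s$. Multiplying over the $d\le\frac32k$ children of the root gives $\overline p/\underline p\le y/x\le e^{2s}$ for large $\ell$.

Now apply~\eqref{e:equalize} at the root. With $a=e^{s}+o(1)$ as $\ell\to\infty$, we get
\[
\overline p-\underline p\le\sup_{r\ge0}\Psi_a(r),\qquad
\Psi_a(r)=\frac\lambda{\lambda+(1+r)^d}-\frac\lambda{\lambda+(1+ar)^d}.
\]
The supremum is Lipschitz in $\log a$. So it remains to show that it equals $\Psi_a(r^-)=p^+-p^-$ when $a=e^s=r^+/r^-$. Put
\[
z=\frac{1+ar}{1+r},\qquad\vartheta=\frac{(1+r)^d}{\lambda+(1+r)^d},\qquad
\Theta(z,\vartheta)=z^{-k/2}\big(1-\vartheta+\vartheta z^d\big).
\]
Differentiation shows that $\Psi_a'(r)=0$ exactly when $\Theta=\sqrt a$. This holds at $r=r^-$, where $z^k=a$ and $1-\vartheta+\vartheta z^d=p^+/p^-=a$.

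Both $z>1$ and $\vartheta$ increase strictly with $r>0$. The function $\Theta$ is strictly increasing in $\vartheta$. It is convex in $\log z$ and equals $1$ at $z=1$, so it increases in $z$ beyond any $z>1$ at which it exceeds $1$. Hence $\Theta$ takes the value $\sqrt a>1$ for only one $r$. As $\Psi_a$ is positive on $(0,\infty)$ and vanishes at both ends, its unique critical point $r^-$ is its maximum.
\end{proof}

\section{Variational bounds}\label{s:variational}

\subsection{The linear program}

\begin{proof}[Proof of Theorem~\ref{t:LP}]
We begin with the upper bound. The last constraint in~\eqref{e:LP} says that $\sum_{v\in S}z_v-|S|y_u\le\log2$ for every nonempty $S\subseteq N(u)$. For multipliers $w_{u,S}\ge0$ put
\[
x_u=\sum_S|S|\,w_{u,S},\qquad c_v=\sum_{(u,S):\,v\in S}w_{u,S}.
\]
By duality we can choose them so that all $x_u\le1$ and $M(G)=b\sum_v(1-c_v)_++\log2\sum w_{u,S}$. If $c_v>1$, move weight from sets $S\ni v$ to $S\setminus\{v\}$, discarding empty sets, until $c_v=1$. This preserves feasibility and does not increase the objective. So we may assume that all $c_v\le1$. Since $\sum_vc_v=\sum_ux_u$,
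\begin{equation}\label{e:dual}
M(G)=b\sum_u(1-x_u)+\log2\sum_{u,S}w_{u,S}.
\end{equation}

Let $A$ contain each vertex independently with probability $1-e^{-b}$. Zhao~\cite{Zhao} proved that $Z_G^2\le Z_{G\times K_2}$ for every graph, where $G\times K_2$ is the bipartite double cover. Summing out one side of the cover,
\[
Z_G^2\le e^{bn}\,\E\exp\Big(b\sum_u\one\{A\cap N(u)=\emptyset\}\Big).
\]
For each $u$,
\[
\one\{A\cap N(u)=\emptyset\}\le1-x_u+\sum_Sw_{u,S}|S|\,\one\{A\cap S=\emptyset\}.
\]
The variable $X_S=\exp(b|S|\one\{A\cap S=\emptyset\})$ depends only on $A\cap S$ and has mean $2-e^{-b|S|}\le2$. Finner's inequality~\cite{Finner} states that $\E\prod_jX_j^{w_j}\le\prod_j(\E X_j)^{w_j}$ for nonnegative functions of independent coordinates, provided that the functions depending on any one coordinate have total weight at most $1$. It applies because $c_v\le1$, and with~\eqref{e:dual} it gives $Z_G^2\le e^{bn+M(G)}$.

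For the lower bound take an optimal solution of~\eqref{e:LP}. Put $a_u=(z_u-y_u)_+\in[0,b]$ and $T=\sum_ua_u\ge M(G)>0$. If $uv$ is an edge with $a_u,a_v>0$, then $(z_v-y_u)+(z_u-y_v)=a_u+a_v$, so
\[
a_ua_v\le\min\{a_u,a_v\}(a_u+a_v)\le a_u(z_v-y_u)_++a_v(z_u-y_v)_+ .
\]
Summing over edges and using the constraints, $\sum_{uv\in E}a_ua_v\le T\log2$.

For $t\in[0,1]$ let $Z(t)$ and $\P_t$ refer to the vertex fugacities $e^{ta_u}-1\le\lambda$. Given any other spins, $v$ is vacant with probability at least $e^{-ta_v}$. Using this and then Jensen's inequality,
\[
\frac{d}{dt}\log Z(t)=\sum_ua_u\P_t(\sigma\cap N(u)=\emptyset)\ge\sum_ua_u\exp\Big(-t\sum_{v\in N(u)}a_v\Big)\ge T4^{-t}.
\]
Since $Z(0)=1$, we conclude that $\log Z_G\ge\log Z(1)\ge\frac3{4\log4}T\ge0.54\,M(G)$.
\end{proof}

\subsection{The mean field approximation}

\begin{proof}[Proof of Theorem~\ref{t:MF}]
In the variables $p_v=\lambda x_v$, the number $B(G)$ is the maximum of
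\[
B_G(p)=\sum_vp_v\log\frac{e\lambda}{p_v}-\sum_{uv\in E}p_up_v .
\]
We may maximize over all $p\ge0$, because lowering a coordinate from above $\lambda$ to $\lambda$ increases $B_G$. As there are no $4$-cycles, every neighbourhood induces a graph of maximum degree at most one, and two vertices have at most one common neighbour.

\emph{Lower bound.} Let $p\in[0,\lambda]^V$ be a maximizer and fix a vertex $v$. From $Z_G=Z_{G-v}+\lambda Z_{G-N[v]}$ we get
\[
\log Z_G\ge h(p_v)+p_v\log\lambda+(1-p_v)\log Z_{G-v}+p_v\log Z_{G-N[v]} .
\]
Here $h(p_v)+p_v\log\lambda\ge p_v\log(e\lambda/p_v)-\lambda^2$. Let $p'$ be obtained from $p$ by dividing the coordinates in $N(v)$ by $1-p_v$. Then
\begin{multline*}
(1-p_v)B_{G-v}(p')+p_vB_{G-N[v]}(p)=B_G(p)-p_v\log\frac{e\lambda}{p_v}\\
+\big(p_v+\log(1-p_v)\big)\sum_{u\in N(v)}p_u-\frac{p_v}{1-p_v}\sum_{uw\in E,\ u,w\in N(v)}p_up_w .
\end{multline*}
Both terms on the second line are $O(d\lambda^3)=O_c(\lambda^2)$. Induction on $n$ gives $\log Z_G\ge B(G)-O_c(\lambda^2n)$.

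\emph{Upper bound.} Now let $p_v=\P(\sigma_v=1)\le\lambda$. Order the vertices, let $S_v$ be the set of earlier neighbours of $v$, and let $P_v=\P(\sigma\cap S_v=\emptyset)$. The entropy of $\sigma_v$ given the earlier spins is at most $P_vh(p_v/P_v)\le p_v\log(eP_v/p_v)$. Since $\log Z_G$ is the entropy of $\sigma$ plus $\E|\sigma|\log\lambda$,
\begin{equation}\label{e:entropy}
\log Z_G\le\sum_vp_v\log\frac{e\lambda}{p_v}+\sum_vp_v\log P_v .
\end{equation}

To estimate $P_v$, set
\[
K=|\sigma\cap S_v|,\qquad Y=\lambda\sum_{u\in S_v}\one\{\sigma\cap N[u]=\emptyset\},\qquad\zeta(t)=\E(1-t)^K .
\]
Removing an occupied vertex $u$ from $\sigma$ shows that $\E Y=\sum_{u\in S_v}p_u\le c$ and that $-\zeta'(t)=\E[Y(1-t)^K]$. Thus $\zeta'+\zeta\,\E Y\le\sqrt{\Var Y}$ on $[0,1]$. Integrating gives $P_v=\zeta(1)\le e^{-\E Y}+\sqrt{\Var Y}$, and so
\[
\log P_v\le-\sum_{u\in S_v}p_u+e^c\sqrt{\Var Y}.
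\]
For distinct nonadjacent $u,w$, the covariance of the corresponding terms of $Y$ equals $\Cov(\sigma_u,\sigma_w)$. The other ordered pairs number at most $2d$, and contribute at most $2c\lambda$ to $\Var Y$.

Put $R=\sum_{u\ne w}\Cov(\sigma_u,\sigma_w)^2$. At most $nd^2$ ordered pairs have a common neighbour, and each has only one. By the Cauchy--Schwarz inequality, the sum of $\Var Y$ over all $v$ is at most $2c\lambda n+d\sqrt{nR}$. Substituting into~\eqref{e:entropy} and using Cauchy--Schwarz again,
\begin{equation}\label{e:cov}
\log Z_G\le B(G)+\lambda e^c\sqrt n\,\big(2c\lambda n+d\sqrt{nR}\big)^{1/2}.
\end{equation}

It remains to make $R$ small by conditioning. Both $\log Z$ and $B$ are additive over disjoint copies, so we may assume that $n$ is large. Let $u,w_1,w_2,\dots$ be a uniformly random ordering of the vertices, and write $\Cov_j$ and $\Var_j$ for moments given the spins on $U_j=\{w_1,\dots,w_j\}$. The martingale $\P(\sigma_u=1\mid\sigma_{U_j})$ takes values in $[0,\lambda]$. Its next increment has conditional variance $\Cov_j(\sigma_u,\sigma_{w_{j+1}})^2/\Var_j(\sigma_{w_{j+1}})$, with $0/0=0$, and the denominator is at most $\lambda$. Hence
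\[
\sum_j\E\Cov_j(\sigma_u,\sigma_{w_{j+1}})^2\le\lambda^3 .
\]
With $\tau=\lambda^{1/5}$, some $j\le\tau n$ therefore satisfies $\E\sum_{u\ne w}\Cov_j(\sigma_u,\sigma_w)^2\le\lambda^3n/\tau$.

Given the spins on $U_j$, the free spins follow the hardcore model on the induced subgraph $G'=G-U_j-N(\sigma\cap U_j)$, and $B(G')\le B(G)$. The difference $\log Z_G-\E\log Z_{G'}$ is the average over $U_j$ of the entropy of $\sigma_{U_j}$ plus $\E|\sigma\cap U_j|\log\lambda$. It is therefore at most $jb\le\tau\lambda n$. Applying~\eqref{e:cov} to $G'$ and using Jensen's inequality,
\[
\log Z_G\le B(G)+\tau\lambda n+\lambda e^cn\big(2c\lambda+c\sqrt{\lambda/\tau}\big)^{1/2}=B(G)+O_c(\lambda^{6/5}n).\qedhere
\]
\end{proof}

\end{document}
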